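\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\set}[2]{\{\, #1 \mid #2 \,\}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cont}{\mathfrak{c}}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\depth}{depth}

\title{First-order properties of cosets pass to finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finitely generated free group, and more generally every virtually special hyperbolic group, has a chain of finite quotients in which each first-order statement about cosets of quasiconvex subgroups eventually has the same truth value as in the group itself. The existence of finite F-inverse covers and the theorems of Ash, Ribes--Zalesskii and Herwig--Lascar are instances of low quantifier complexity. In the same language, a hyperbolic group is an elementary substructure of its profinite completion if, and only if, its quasiconvex subgroups are separable.
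\end{abstract}
\maketitle

\section{Introduction}
Several central results on finite monoids say that a finite group can take over some task of a free group. One of them is the theorem of Ribes and Zalesskii \cite{RZ}.

\begin{theorem}\label{thm:rz}
Let $H_1,\dots,H_n$ be finitely generated subgroups of a free group $F$ and let $g\notin H_1\cdots H_n$. Then $\varphi(g)\notin\varphi(H_1\cdots H_n)$ for some homomorphism $\varphi$ from $F$ to a finite group.
\end{theorem}

The theorems of Ash \cite{Ash} and of Herwig and Lascar \cite{HL} do the same for finite systems of coset conditions. A harder task was set by Henckell and Rhodes \cite{HR}. A free group provides an F-inverse cover for every inverse monoid, and they asked for a finite substitute.

\begin{theorem}\label{thm:finverse}
Every finite inverse monoid has a finite F-inverse cover.
\end{theorem}

Bitterlich \cite{Bit} derived Theorem~\ref{thm:finverse} from a theorem of Otto on acyclic groupoids. The original proof of the latter needed repair, and a complete proof of Theorem~\ref{thm:finverse} was given by Auinger, Bitterlich and Otto \cite{ABO1}. In \cite{ABO2} these authors strengthen the theorems of Ash and Herwig--Lascar, and they view all these results as instances of \emph{finite approximation of free groups}. This raises the question of which properties of a free group can be simulated in its finite quotients.

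We show that all first-order properties of cosets can. The \emph{coset language} of a hyperbolic group $G$ has the unary functions $x\mapsto xg$ for $g\in G$, and the binary relations $x^{-1}y\in H$ for the quasiconvex subgroups $H$. In a quotient of $G$ we use the images of $g$ and $H$. In a free group of finite rank, the quasiconvex subgroups are the finitely generated ones.

\begin{theorem}\label{thm:finite}
Let $G$ be a free group of finite rank or, more generally, a virtually special hyperbolic group. There is a chain $N_1\supseteq N_2\supseteq\cdots$, cofinal among the normal subgroups of finite index, with the following property. For every first-order formula $\psi$ of the coset language and all $g_1,\dots,g_n\in G$, the equivalence
\[ G\models\psi(g_1,\dots,g_n)\quad\Longleftrightarrow\quad G/N_i\models\psi(g_1N_i,\dots,g_nN_i)\]
holds for all but finitely many $i$.
\end{theorem}

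Theorem~\ref{thm:rz} and the group-theoretic form of the Herwig--Lascar Theorem concern positive existential formulas. Theorem~\ref{thm:finverse} concerns a universal sentence. Otto's coset acyclicity \cite{Otto} is expressed by $\forall\exists$ sentences. Theorem~\ref{thm:finite} puts no restriction on quantifiers or negations. For example, it covers every identity between sets that are built from cosets by union, product, inversion and complement. By Agol's theorem \cite{Agol} it applies to all cubulated hyperbolic groups, among them the fundamental groups of closed hyperbolic surfaces and $3$-manifolds.

For the profinite completion $\widehat G$, where we use the closures of the subgroups $H$, we obtain a characterisation.

\begin{theorem}\label{thm:profinite}
Let $G$ be a hyperbolic group. The natural map $G\to\widehat G$ is an elementary embedding in the coset language if, and only if, every quasiconvex subgroup of $G$ is separable.
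\end{theorem}

The proof has two parts. In Section~\ref{sec:iso} we show that quotients in which solutions of coset equations lift to $G$ converge to $G$ in first-order logic. This is the main new step. It works by letting one fixed free product act simply transitively on every limit of such quotients. In Section~\ref{sec:lifting} we construct finite quotients with the lifting property. Section~\ref{sec:monoids} translates the results into a first-order version of Ash's Theorem for arbitrary finite monoids, and shows what does not transfer.

The closest earlier work on lifting is \cite{ABO2}, which treats free groups by an elementary construction. We claim no novelty for lifting in that case. Shepherd \cite{She} obtains connected intersections of elevations in finite covers of special cube complexes. Our construction follows the Dehn filling method of Agol, Groves and Manning \cite{AGM09}, and it adapts an argument of Groves and Manning \cite[Section~6]{GM23} that keeps unsolvable coset equations unsolvable. It rests on Wise's Malnormal Special Quotient Theorem and gives no bounds on the size of the quotients. On the logical side, first-order equivalence has been studied for acyclic Cayley structures with subgroups spanned by sets of generators \cite{CO}, and for right-angled buildings \cite{BMZ}.

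\section{Coset structures}\label{sec:prelim}
\subsection*{Basic definitions}
Throughout, $G$ is an infinite hyperbolic group; for finite groups there is nothing to prove. A subgroup is \emph{separable} if it is closed in the profinite topology. The group $G$ is \emph{virtually special} if a subgroup of finite index is the fundamental group of a compact special cube complex. In that case all quasiconvex subgroups are separable \cite{HW}. The trivial subgroup is quasiconvex, so this includes residual finiteness.

We consider groups $\Gamma$ that come with a homomorphism $G\to\Gamma$ and with a subgroup $H^\Gamma$ for every quasiconvex $H\le G$. For a quotient of $G$ this subgroup is the image of $H$, for $\widehat G$ it is the closure of the image, and for an ultraproduct it is the ultraproduct of these subgroups. We write $g$ also for the image of $g\in G$. The \emph{coset structure} of $\Gamma$ has the functions $x\mapsto xg$ and the relations
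\[ x\mathrel{E_H}y\quad:\Longleftrightarrow\quad x^{-1}y\in H^\Gamma. \]
If we keep only the relations $E_H$ with $H$ in a set $\cH$, we speak of the \emph{$\cH$-coset structure}. Left translations are automorphisms, so
\begin{equation}\label{eq:param}
\Gamma\models\psi(g_1,\dots,g_n)\quad\Longleftrightarrow\quad\Gamma\models\forall x\,\psi(xg_1,\dots,xg_n).
\end{equation}
It therefore suffices to transfer sentences.

All ultraproducts are taken over a non-principal ultrafilter $\cU$ on $\mathbb N$. We write $G^*$ for the ultrapower of $G$, $H^*$ for $H^{G^*}$, and $\cont$ for $2^{\aleph_0}$.

\subsection*{Coset equations}
A \emph{coset equation} has the form
\[ x_1c_1x_2c_2\cdots x_nc_n=1,\qquad x_j\in H_j, \]
with constants $c_j\in G$ and quasiconvex subgroups $H_j$. A \emph{solution} in $\Gamma$ is a tuple with $x_j\in H_j^\Gamma$ that satisfies the equation.

\begin{definition}
Let $\pi\colon\Gamma\to\Gamma'$ be a homomorphism that respects the constants and satisfies $\pi(H^\Gamma)=H^{\Gamma'}$ for all $H$. We say that $\pi$ \emph{lifts} a coset equation if every solution in $\Gamma'$ is the image of a solution in $\Gamma$. A sequence of surjections $\varphi_i\colon G\to Q_i$ is a \emph{lifting sequence} if every coset equation is lifted by all but finitely many $\varphi_i$.
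\end{definition}

\subsection*{Intersections of conjugates}
Let $\cH$ be a finite set of quasiconvex subgroups. We write $\cI(\cH)$ for the set of all intersections of non-empty families of conjugates of members of $\cH$. Let $\cC$ be the disjoint union of the $G$-sets $G/H$, $H\in\cH$, and let $\Fix(I)$ be the set of points of $\cC$ fixed by a subgroup $I$. Every $I\in\cI(\cH)$ is the pointwise stabiliser of $\Fix(I)$. The next lemma is well known; see \cite{GMRS}.

\begin{lemma}\label{lem:intersections}
\begin{enumerate}[label=(\roman*)]
\item The numbers $|\Fix(I)|$, for infinite subgroups $I\le G$, are bounded.
\item The members of $\cI(\cH)$ are quasiconvex, and the infinite ones fall into finitely many conjugacy classes.
\item Each infinite $I\in\cI(\cH)$ has finite index in its commensurator $\Comm(I)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every infinite subgroup of $G$ contains an element $z$ of infinite order. Let $\cC(z)$ be the set of cosets fixed by a non-zero power of $z$. Such a coset accumulates at both fixed points of $z$ in the boundary. By quasiconvexity it passes within a distance $R=R(G,\cH)$ of every point of a geodesic joining these two points. So a translate of $\cC(z)$ lies in the finite set of cosets that meet the $R$-ball about $1$. This gives (i) and (ii), since finite intersections of quasiconvex subgroups are quasiconvex.

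For (iii) take $z\in I$. The cosets fixed by some subgroup of finite index in $I$ form a subset of $\cC(z)$ that contains $\Fix(I)$. The group $\Comm(I)$ permutes this finite set, and the kernel of the action lies in $I$.
\end{proof}

\begin{lemma}\label{lem:normalise}
Suppose that all quasiconvex subgroups of $G$ are separable. There are a normal subgroup $G_0$ of finite index and a family $\cK$ of quasiconvex subgroups of $G_0$ such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\cK$ contains $G_0$ and $H\cap G_0$ for all $H\in\cH$. It is closed under intersections and under conjugation by $G$.
\item Each non-trivial $K\in\cK$ is infinite and is its own normaliser in $G_0$.
\item The non-trivial members of $\cK$ fall into finitely many $G_0$-conjugacy classes. These have representatives $K_1,\dots,K_m=G_0$ such that every non-trivial $J\in\cK$ with $J\subsetneq K_j$ is conjugate in $G_0$ to some $K_i$ with $i<j$.
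\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $G\in\cH$. By Lemma~\ref{lem:intersections} and separability, there is a normal subgroup $G_0$ of finite index with $G_0\cap\Comm(I)\subseteq I$ for all infinite $I\in\cI(\cH)$. We can take $G_0$ torsion-free, as $G$ is residually finite and has finitely many conjugacy classes of torsion elements.

Put $\cK=\set{I\cap G_0}{I\in\cI(\cH)}$. Then (i) is clear. The normaliser of a non-trivial $I\cap G_0$ lies in $\Comm(I)$, which gives (ii). Each $K\in\cK$ is the pointwise stabiliser of $\Fix(K)$ in $G_0$. So we obtain (iii) by listing the representatives in order of decreasing $|\Fix(K)|$.
\end{proof}

\section{Constructing isomorphisms using lifting sequences}\label{sec:iso}
Up to and including the proof of Theorem~\ref{thm:iso} we assume that all quasiconvex subgroups of $G$ are separable.

\subsection*{Limits}
\begin{definition}
A \emph{limit} of $G$ is either $\widehat G$ or the ultraproduct $\prod_iQ_i/\cU$ of a lifting sequence $\varphi_i\colon G\to Q_i$.
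\end{definition}

Limits have cardinality at most $\cont$. The constant sequence of identity maps shows that $G^*$ is a limit. The aim of this section is the following result.

\begin{theorem}\label{thm:iso}
For every finite set $\cH$ of quasiconvex subgroups, the $\cH$-coset structures of all limits of $G$ are isomorphic.
\end{theorem}

We use a theorem of Minasyan \cite{Min}: under our assumption, every product $gH_1\cdots H_n$ with quasiconvex $H_j$ is closed in the profinite topology of $G$.

\begin{lemma}\label{lem:limit}
For every limit $\Gamma$ there is a surjective homomorphism $\pi\colon G^*\to\Gamma$ that respects the constants, satisfies $\pi(H^*)=H^\Gamma$, and lifts all coset equations.
\end{lemma}
\begin{proof}
For an ultraproduct, apply the maps $\varphi_i$ coordinatewise.

For $\Gamma=\widehat G$, send a sequence to its limit along $\cU$. Since $\widehat G$ is compact and metrisable, $\pi(H^*)$ is the closure $\overline H$. Let $(\xi_1,\dots,\xi_n)$ be a solution of a coset equation in $\widehat G$, and let $N$ be normal of finite index in $G$. Choose $h_j\in H_j$ with $\xi_j\in h_j\overline{H_j\cap N}$. Then $1$ lies in the closure of
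\[ h_1(H_1\cap N)c_1\cdots h_n(H_n\cap N)c_n. \]
This set is closed in $G$ by Minasyan's theorem. So the equation has a solution in $G$ that agrees with $(\xi_j)$ modulo $\overline N$. Letting $N$ run through a cofinal chain, we get solutions in $G$ that converge to $(\xi_j)$. They define the required solution in $G^*$.
\end{proof}

Lifting the equations $xc=1$ shows that $G$ embeds in every limit $\Gamma$ and that $G\cap H^\Gamma=H$. Also $(gHg^{-1})^\Gamma=gH^\Gamma g^{-1}$ for $g\in G$.

We now fix $\cH$, and we fix $G_0$, $\cK$ and $K_1,\dots,K_m$ as in Lemma~\ref{lem:normalise}. For a non-trivial $K\in\cK$ and a limit $\Gamma$, put
\[ \Gamma_K^-=\langle\, K,\ J^\Gamma\mid J\in\cK,\ J\subsetneq K\,\rangle\le K^\Gamma. \]
We determine the relations in this subgroup and then its index.

\subsection*{A presentation}
Let $\Delta_K(\Gamma)$ be the free product of $K$ and of copies of the groups $J^\Gamma$, for $J\in\cK$ with $J\subsetneq K$, modulo the following relations.
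\begin{enumerate}[label=(R\arabic*)]
\item For $J'\subseteq J$, each $u$ in the copy of $J'^\Gamma$ equals the element $u$ in the copy of $J^\Gamma$.
\item Each $u\in J$ is the same element in the copy of $J^\Gamma$ and in $K$.
\item For $k\in K$ and $u$ in the copy of $J^\Gamma$, the product $k\cdot u\cdot k^{-1}$ equals the element $kuk^{-1}$ in the copy of $(kJk^{-1})^\Gamma$.
\end{enumerate}

\begin{lemma}\label{lem:presentation}
The natural homomorphism $\Delta_K(\Gamma)\to\Gamma$ is injective.
\end{lemma}
\begin{proof}
By (R3), every element of $\Delta_K(\Gamma)$ is represented by a word $u_1\cdots u_nk$ with $u_i\in J_i^\Gamma$ and $k\in K$. Suppose that the word has value $1$ in $\Gamma$. We may assume $n\ge1$. Then $(u_1,\dots,u_n)$ solves a coset equation, and the solution lifts to $G^*$. As $\pi$ induces a homomorphism $\Delta_K(G^*)\to\Delta_K(\Gamma)$, it suffices to treat $\Gamma=G^*$.

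\emph{Step 1: a tree.} Fix $J_1,\dots,J_n$ and $k$. For a solution $(u_i)$ write $x_0=1$ and $x_i=u_1\cdots u_i$. We claim that there is a finite set $B\subseteq G$ such that, for every solution in $G$, there are a tree $T$ with at most $2n$ vertices, vertices $t_0,\dots,t_n=t_0$, and a map $f$ from the vertices of $T$ to $G$, with
\begin{align*}
f(t_i)&\in x_iB &&\text{for all } i,\\
f(t)&\in x_{i-1}J_iB &&\text{for all $t$ on the path from $t_{i-1}$ to $t_i$.}
\end{align*}
Apply Gromov's tree approximation \cite[Chapter~2]{GH} to $x_0,\dots,x_{n-1}$. It gives a metric tree spanned by points $t_0,\dots,t_{n-1}$, and a map $f$ from it to $G$ that preserves distances up to a bounded additive error and sends $t_i$ boundedly close to $x_i$. The bounds depend only on $G$ and $n$. Take the $t_i$ and the branch points as vertices. Put $t_n=t_0$, noting that $x_n=k^{-1}$ is at bounded distance from $x_0$. If $t$ lies between $t_{i-1}$ and $t_i$, then $f(t)$ is at bounded distance from a geodesic $[x_{i-1},x_i]$. By quasiconvexity it is then at bounded distance from $x_{i-1}J_i$. This proves the claim.

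There are only finitely many such trees, so the claim is a first-order statement about the group $G$ with predicates for the $J_i$. By \L o\'s's Theorem it holds for solutions in $G^*$, with the same set $B$.

\emph{Step 2: subdivision.} Call $y,z\in G^*$ \emph{close} if $yG=zG$. For each inner vertex $t$ of the path from $t_{i-1}$ to $t_i$, choose a point of $x_{i-1}J_i^*$ that is close to $f(t)$. These points split $u_i$ into a product of elements of $J_i^*$. We obtain a word $v_1\cdots v_\ell k$ that represents the same element of $\Delta_K(G^*)$, together with a closed walk $s_0,\dots,s_\ell=s_0$ in $T$. Consecutive vertices of the walk are equal or adjacent, and
\begin{equation}\label{eq:walk}
v_1\cdots v_r\text{ is close to }f(s_r)\qquad(0\le r\le\ell).
\end{equation}

\emph{Step 3: cancellation.} We show by induction on $\ell$ that every word with value $1$ in $G^*$ that has such a walk is trivial in $\Delta_K(G^*)$. If $\ell=0$, then $k=1$. If $\ell>0$, the walk pauses or backtracks, because $T$ is a tree.
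\begin{enumerate}[label=\arabic*.]
\item Suppose $s_{r-1}=s_r$ and $v_r\in J^*$. Then $v_r\in J^*\cap G=J$ by \eqref{eq:walk}. By (R2), the letter $v_r$ equals an element $c\in K$.
\item Suppose $s_{r-1}=s_{r+1}$, with $v_r\in J^*$ and $v_{r+1}\in J'^*$. Then $c=v_rv_{r+1}$ lies in $G$ by \eqref{eq:walk}. By \L o\'s's Theorem, $c=aa'$ for some $a\in J$ and $a'\in J'$. In particular $c\in K$. Now
\[ w=a^{-1}v_r=a'v_{r+1}^{-1}\in J^*\cap J'^*=(J\cap J')^*. \]
By (R1) and (R2), the product $v_r\cdot v_{r+1}=a\cdot w\cdot w^{-1}\cdot a'$ equals $c$ in $\Delta_K(G^*)$.
\end{enumerate}
In both cases we replace one or two letters by $c$, and we move $c$ to the right end by (R3). This multiplies the later partial products on the right by $c^{-1}$. So \eqref{eq:walk} holds for the shorter word and the walk with the one or two steps deleted.
\end{proof}

\begin{lemma}\label{lem:index}
The index of $\Gamma_K^-$ in $K^\Gamma$ is $1$ or $\cont$, and it is the same for all limits $\Gamma$.
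\end{lemma}
\begin{proof}
Enumerate the expressions $J_1\cdots J_rk$ with $r\ge0$, $J_i\in\cK$, $J_i\subsetneq K$ and $k\in K$. Let $S_n\subseteq K$ be the union of the first $n$ of these sets, and let $S_n^\Gamma$ be the corresponding union in $\Gamma$. Then $\Gamma_K^-=\bigcup_nS_n^\Gamma$. If $K=S_n$ for some $n$, then $K^*=S_n^{G^*}$, and the index is $1$ in every limit.

Assume that $K\ne S_n$ for all $n$. Inverses and left $K$-translates of the enumerated sets are again among these sets. Hence finitely many left translates of $S_n\cup S_n^{-1}$ never cover $K$. We show that the index is at least $\cont$, and hence equal to $\cont$.

Let $\Gamma$ be the ultraproduct of a lifting sequence. For each $n$, choose elements $a_w\in K$, indexed by $w\in\{0,1\}^n$, with $a_w^{-1}a_{w'}\notin S_n$ for $w\ne w'$. These conditions say that finitely many coset equations are unsolvable. So for all large $i$,
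\[ \varphi_i(a_w^{-1}a_{w'})\notin\varphi_i(S_n)\qquad(w\ne w'). \]
Let $n(i)$ be the largest $n\le i$ for which this holds. Then $n(i)\to\infty$. For $\xi\in\{0,1\}^{\mathbb N}$, write $\xi|n$ for its prefix of length $n$. The sequences $(\varphi_i(a_{\xi|n(i)}))_i$ represent elements of $K^\Gamma$ that lie in pairwise distinct left cosets of $\Gamma_K^-$.

Let $\Gamma=\widehat G$. The set $S_n^\Gamma$ is closed in $\overline K$. If it had non-empty interior, finitely many of its left $K$-translates would cover $\overline K$. By Lemma~\ref{lem:limit} the corresponding translates of $S_n$ would cover $K$, which is not the case. So the equivalence relation $x^{-1}y\in\Gamma_K^-$ is meagre on the perfect Polish space $\overline K$. By Mycielski's theorem \cite[19.1]{Kec} it has $\cont$ classes.
\end{proof}

\subsection*{The free product construction}
For $j=1,\dots,m$, let $A_j$ be the trivial group if the index in Lemma~\ref{lem:index} is $1$ for $K_j$. Otherwise let $A_j$ be a free group of rank $\cont$. Put
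\[ \Lambda=G_0*A_1*\dots*A_m, \]
and for $K\in\cK$ put
\begin{align*}
\Lambda_K&=\langle\,K,\ gA_jg^{-1}\mid g\in G_0,\ gK_jg^{-1}\subseteq K\,\rangle,\\
\Lambda_K^-&=\langle\,K,\ \Lambda_J\mid J\in\cK,\ J\subsetneq K\,\rangle.
\end{align*}
None of these groups depends on a limit. We have $\Lambda_{G_0}=\Lambda$, $\Lambda_J\subseteq\Lambda_K$ for $J\subseteq K$, and $\Lambda_{gKg^{-1}}=g\Lambda_Kg^{-1}$ for $g\in G_0$.

By Lemma~\ref{lem:normalise}~(ii), $\Lambda_{K_j}$ is generated by $\Lambda_{K_j}^-$ and $A_j$. By Lemma~\ref{lem:normalise}~(iii), $\Lambda_{K_j}^-$ lies in $G_0*A_1*\dots*A_{j-1}$. Therefore
\begin{equation}\label{eq:free}
\Lambda_{K_j}=\Lambda_{K_j}^-*A_j
\qquad\text{and}\qquad
[\Lambda_{K_j}:\Lambda_{K_j}^-]=[K_j^\Gamma:\Gamma_{K_j}^-]
\end{equation}
for every limit $\Gamma$.

\begin{lemma}\label{lem:action}
Let $\Gamma$ be a limit and $\Gamma_0=G_0^\Gamma$. Right multiplication by $G_0$ extends to a right action of $\Lambda$ on the set $\Gamma_0$ such that, for all $K\in\cK$,
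\begin{equation}\label{eq:orbits}
\Lambda_K\text{ acts freely, and its orbits are the cosets }xK^\Gamma.
\end{equation}
\end{lemma}
\begin{proof}
Property \eqref{eq:orbits} is invariant under conjugation by $G_0$, and it is trivial for $K=1$. Since $\Lambda$ is a free product, we may choose the actions of $A_1,\dots,A_m$ one after another. Suppose that $A_1,\dots,A_{j-1}$ act and that \eqref{eq:orbits} holds for $K_1,\dots,K_{j-1}$. Write $K=K_j$. Then \eqref{eq:orbits} holds for all $J\subsetneq K$ in $\cK$. So $\Lambda_K^-$ acts, and its orbits are the cosets $x\Gamma_K^-$.

We show that this action is free. For $y\in\Gamma_0$ and $u\in J^\Gamma$ with $J\subsetneq K$, let $\lambda_J(y,u)$ be the unique element of $\Lambda_J$ that moves $y$ to $yu$. Let $K$ and the groups $J^\Gamma$ act on $\Gamma_0\times\Lambda$ by
\[ (y,\mu)\cdot k=(yk,\mu k),\qquad (y,\mu)\cdot u=(yu,\mu\lambda_J(y,u)). \]
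By uniqueness of $\lambda_J(y,u)$, these are group actions, and they satisfy (R1)--(R3). Here we use, respectively,
\[ \Lambda_{J'}\subseteq\Lambda_J,\qquad J\subseteq\Lambda_J,\qquad k\Lambda_Jk^{-1}=\Lambda_{kJk^{-1}}. \]
Hence $\Delta_K(\Gamma)$ acts on $\Gamma_0\times\Lambda$.

Let $\lambda\in\Lambda_K^-$ fix $y$. Write $\lambda=\lambda_1\cdots\lambda_r$, with each factor in $K$ or in some $\Lambda_J$, and let $y_s$ be the image of $y$ under $\lambda_1\cdots\lambda_s$. Then $y_{s-1}^{-1}y_s$ lies in $K$ or in $J^\Gamma$ accordingly. The product of these letters is an element of $\Delta_K(\Gamma)$ that sends $(y,1)$ to $(y,\lambda)$. Its value in $\Gamma$ is $y^{-1}y=1$. By Lemma~\ref{lem:presentation} it is trivial, so $\lambda=1$.

Now let $C=xK^\Gamma$ be a coset in $\Gamma_0$. Both $C$ and $\Lambda_K$ are free right $\Lambda_K^-$-sets, and by \eqref{eq:free} they have the same number of orbits. Choose a $\Lambda_K^-$-equivariant bijection $\Lambda_K\to C$, and use it to transport right multiplication by $A_j$ to $C$. Doing this for every $C$ defines the action of $A_j$ on $\Gamma_0$. Each chosen bijection is equivariant for $\Lambda_K^-$ and for $A_j$, and hence for $\Lambda_K$. This gives \eqref{eq:orbits} for $K$.
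\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $\Gamma$ and $\Gamma'$ be limits. By Lemma~\ref{lem:action}, $\Lambda$ acts simply transitively on $\Gamma_0$ and on $\Gamma'_0$. A $\Lambda$-equivariant bijection $\theta\colon\Gamma_0\to\Gamma'_0$ commutes with right multiplication by $G_0$. It preserves and reflects $E_K$ for all $K\in\cK$, because the classes of $E_K$ are the $\Lambda_K$-orbits.

Let $T$ be a transversal for $G_0$ in $G$. The subgroup $\Gamma_0$ is normal in $\Gamma$, and $\Gamma$ is the disjoint union of the sets $\Gamma_0t$ with $t\in T$. The same holds for $\Gamma'$. Extend $\theta$ by $\theta(xt)=\theta(x)t$. The extension commutes with right multiplication by $G$. For $x,y\in\Gamma_0$, $t,t'\in T$ and $K\in\cK$ we have
\[ xt\mathrel{E_K}yt'\quad\Longleftrightarrow\quad t=t'\text{ and }x\mathrel{E_{tKt^{-1}}}y. \]
So the extension still preserves and reflects every $E_K$. Finally, let $H\in\cH$ and $K=H\cap G_0$, and write $H=SK$ with $S$ finite. In every limit, $x\mathrel{E_H}y$ holds if, and only if, $xs\mathrel{E_K}y$ for some $s\in S$. Thus $\theta$ is an isomorphism of $\cH$-coset structures.
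\end{proof}

\subsection*{Proofs of the transfer theorems}
\begin{proof}[Proof of Theorem~\ref{thm:profinite}]
Suppose that all quasiconvex subgroups are separable. A sentence mentions only finitely many of them. By Theorem~\ref{thm:iso} it has the same truth value in $\widehat G$ as in $G^*$, and hence as in $G$. By \eqref{eq:param}, the map $G\to\widehat G$ is elementary.

Conversely, suppose that the map is elementary and let $g\notin H$. Then $1\mathrel{E_H}g$ fails in $\widehat G$, so $g$ is not in the closure of $H$.
\end{proof}

For the finite version we need one more ingredient. Its proof occupies Section~\ref{sec:lifting}.

\begin{lemma}\label{lem:lifting}
Let $G$ be a virtually special hyperbolic group, $\cE$ a finite set of coset equations, and $G_1$ a normal subgroup of finite index. There is a normal subgroup $N\subseteq G_1$ of finite index such that $G\to G/N$ lifts all equations in $\cE$.
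\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
There are countably many coset equations and countably many normal subgroups of finite index. Enumerate both. By Lemma~\ref{lem:lifting}, choose $N_i$ inside $N_{i-1}$ and inside the $i$-th subgroup, so that $G\to G/N_i$ lifts the first $i$ equations. This is a lifting sequence.

Suppose that a sentence had different truth values in $G$ and in $G/N_i$ for infinitely many $i$. Choose $\cU$ to contain the set of these $i$. Then the sentence distinguishes the limits $G^*$ and $\prod_i(G/N_i)/\cU$, contrary to Theorem~\ref{thm:iso}. Now apply \eqref{eq:param}.
\end{proof}

\section{Transfer theorems for monoids}\label{sec:monoids}
Let $P$ be a finite alphabet with a fixed-point-free involution, and let $F$ be the free group over $P$. Let $M$ be a finite monoid with a homomorphism $u\mapsto u^M$ from $P^*$ onto $M$. We do not assume that $M$ is inverse.

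Let $Q$ be $F$, $\widehat F$ or a finite quotient of $F$. For $m\in M$, let $R_m^Q$ be the closure of $\set{u^Q}{u\in P^*,\ u^M=m}$ in the profinite topology of $Q$. For finite $Q$, these sets describe the canonical relational morphism from $M$ to $Q$. Let $Q[M]$ be the set $Q$ with the functions $x\mapsto xp$ for $p\in P$, and the relations $x^{-1}y\in R_m^Q$ for $m\in M$.

\begin{theorem}\label{thm:monoids}
Let $(N_i)$ be the chain of Theorem~\ref{thm:finite} for $F$. For every finite monoid $M$ as above and every first-order sentence $\psi$, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\psi$ holds in $F[M]$.
\item $\psi$ holds in $\widehat F[M]$.
\item $\psi$ holds in $(F/N_i)[M]$ for all but finitely many $i$.
\end{enumerate}
Given $M$ and $\psi$, it is decidable whether these conditions hold.
\end{theorem}
\begin{proof}
The set $L_m=\set{u^F}{u^M=m}$ is a rational subset of $F$. Following Pin and Reutenauer \cite{PR}, replace every star in a rational expression for $L_m$ by the generated subgroup. This computes a finite union $L_m'$ of sets $gH_1\cdots H_r$ with finitely generated subgroups $H_j$. In a finite group every submonoid is a subgroup, so $L_m$ and $L_m'$ have the same image in every finite quotient.

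By Theorem~\ref{thm:rz}, $R_m^F=L_m'$. For the other groups $Q$, the set $R_m^Q$ is given by the same expression with $H_j^Q$ in place of $H_j$. So a single existential formula of the coset language defines $x^{-1}y\in R_m^Q$ in all these groups. The equivalences now follow from Theorems~\ref{thm:finite} and~\ref{thm:profinite}.

The reduced words representing elements of $L_m'$ form a computable regular language. Hence $x^{-1}y\in L_m'$ is definable in monadic second-order logic on the Cayley tree of $F$. Decidability follows from Rabin's theorem \cite{Rab}.
\end{proof}

The simplest sentences with negation ask which sets occur as \emph{fibres} $\set{m\in M}{g\in R_m^Q}$ of elements $g\in Q$. They already contain Theorem~\ref{thm:finverse}.

\begin{corollary}
For all but finitely many $i$, the groups $F/N_i$ and $F$ have exactly the same family of fibres in $M$. If $M$ is a $P$-generated inverse monoid, then for these $i$ the monoid $\set{(u^M,u^{F/N_i})}{u\in P^*}$ is a finite F-inverse cover of $M$.
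\end{corollary}
\begin{proof}
For each subset of $M$, one sentence says that it is a fibre. This gives the first claim.

Let $M$ be inverse, $m=w^M$ and $e=mm^{-1}$. Then $L_e$ is a rational, hence finitely generated, subgroup of $F$, and $L_m=L_ew^F$. So $L_m$ is closed, and the fibre of $g\in F$ is $\set{u^M}{u^F=g}$. Its greatest element is the value of the reduced word for $g$. Hence every fibre of $F/N_i$ has a greatest element. This says that $F/N_i$ is strongly compatible with $M$ in the sense of \cite{Bit}, where it is shown that the displayed monoid is then an F-inverse cover.
\end{proof}

We add three remarks on the scope of Theorem~\ref{thm:finite}. Let $F$ be free on $a$ and $b$.

First, the binary multiplication cannot be added to the language. Squaring is injective but not surjective in $F$, and this is impossible in a finite group.

Second, the theorem fails for monadic second-order logic. In $F$, but in no finite quotient, some set is closed under $x\mapsto xa$ and not under $x\mapsto xa^{-1}$.

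Third, the conclusion does not hold for all sufficiently deep quotients. Let $N$ be normal of finite index, and let $r$ and $s$ be the orders of $a$ and $b$ modulo $N$. In $F/[N,N]N^2$ the four points $1,a^r,a^rb^s,b^s$ are distinct, and they form a cycle that alternates between $E_{\langle a\rangle}$ and $E_{\langle b\rangle}$. There is no such cycle in $F$. In particular, Theorem~\ref{thm:finite} does not follow from Theorem~\ref{thm:profinite} by passing to deep quotients.

\section{Constructing finite quotients that lift solutions}\label{sec:lifting}
It remains to prove Lemma~\ref{lem:lifting}. We make the subgroups in the equations finite by a succession of Dehn fillings, each of which lifts the equations. We first state the results on fillings that we use.

\subsection*{Dehn fillings and the Theorem of Wise}
Let $\cP$ be a finite family of infinite, proper, quasiconvex subgroups of $G$. Suppose that $\cP$ is \emph{almost malnormal}: if $P\cap gP'g^{-1}$ is infinite for $P,P'\in\cP$, then $P=P'$ and $g\in P$. Then $G$ is hyperbolic relative to $\cP$ \cite{Bow}.

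The \emph{cusped space} $X$ is obtained from a Cayley graph of $G$ by attaching a combinatorial horoball to every coset $gP$ \cite{GM08}. This horoball has stabiliser $gPg^{-1}$. The \emph{depth} of a point is its distance from the Cayley graph. Two elements of $G$ at distance at most $R$ in $X$ are at word distance at most $R2^R$.

A \emph{filling} is a quotient $\bar G=G/N$, where $N$ is the normal closure of subgroups $N_P\trianglelefteq P$ of finite index, one for each $P\in\cP$. We use a bar for images in $\bar G$, and we write $\bar X$ for the cusped space of $\bar G$ relative to the groups $\bar P$. A statement holds for \emph{sufficiently long} fillings if it holds whenever the $N_P$ avoid a certain finite subset of $G\setminus\{1\}$. A filling is an \emph{$H$-filling} if $gN_Pg^{-1}\subseteq H$ whenever $H\cap gPg^{-1}$ is infinite.

\begin{theorem}\label{thm:filling}
\begin{enumerate}[label=(\roman*)]
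\item There is a $\delta$ such that $X$ is $\delta$-hyperbolic and, for all sufficiently long fillings, $N\cap P=N_P$, the group $\bar G$ is hyperbolic, and $\bar X$ is $\delta$-hyperbolic.
\item For every quasiconvex $H$ there is a $\lambda$ such that every point $p$ on a geodesic of $X$ with ends in $H$ satisfies $d(p,H)\le\lambda+\depth(p)$. For all sufficiently long $H$-fillings, $\bar H$ is quasiconvex in $\bar G$ and satisfies this inequality in $\bar X$ with the same $\lambda$.
\item For every $D$, all sufficiently long fillings have the following property. If $1\ne z\in N$, then a geodesic $[1,z]$ in $X$ contains a point of depth at least $D$ in a horoball $A$, such that $d(1,kz)<d(1,z)$ for some $k\in N\cap\Stab(A)$.
\item If $G$ is virtually special, there are subgroups $\dot P\le P$ of finite index such that $\bar G$ is virtually special whenever $N_P\subseteq\dot P$ for all $P$.
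\end{enumerate}
\end{theorem}

Part (i) is the Dehn filling theorem \cite{Osin,GM08}, with the uniform constant from \cite{AGM09}. Part (ii) is the uniform relative quasiconvexity of images; see \cite[Section~4]{AGM09} and, for groups with torsion, \cite[Appendix]{Agol} and \cite{GM21}. Part (iii) is the Greendlinger Lemma of \cite[Section~6]{GM23}. Part (iv) is Wise's Malnormal Special Quotient Theorem \cite{Wise}; see also \cite{AGM16}.

\begin{lemma}\label{lem:onefilling}
A coset equation with subgroups $H_1,\dots,H_n$ is lifted by all sufficiently long fillings that are $H_j$-fillings for every $j$.
\end{lemma}
\begin{proof}
We first note that for each quasiconvex $H$ there is a $D_H$ with the following property. If a geodesic of $X$ with ends in $H$ reaches depth greater than $D_H$ in a horoball $A$, then $H\cap\Stab(A)$ is infinite.

Indeed, by Theorem~\ref{thm:filling}~(ii) the geodesic enters and leaves $A$ at points of the underlying coset $gP$ that are within distance $\lambda$ of $H$. The cosets $gP$ that come this near to $H$ fall into finitely many $H$-orbits. The points of $gP$ within distance $\lambda$ of $H$ form finitely many orbits under $H\cap gPg^{-1}$. So if this group is finite, the distance between the entry and exit points is uniformly bounded, and so is the depth.

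Choose $D$ larger than $2n\delta+D_{H_j}+d(1,c_j)$ for all $j$, and take a filling so long that Theorem~\ref{thm:filling}~(i) and (iii) apply. Given a solution in $\bar G$, choose preimages $h_j\in H_j$ for which
\[ z=h_1c_1\cdots h_nc_n\in N \]
has least distance from $1$ in $X$. Suppose $z\ne1$, and take $A$ and $k$ as in Theorem~\ref{thm:filling}~(iii).

The partial products of $z$ span a geodesic polygon with $2n$ sides besides $[1,z]$. One of these sides passes within $2n\delta$ of the deep point on $[1,z]$. So it reaches depth at least $D-2n\delta$ in $A$. The sides belonging to the constants $c_j$ are too short for this. Hence the side is $[y,yh_j]$ for some $j$, where $y=h_1c_1\cdots h_{j-1}c_{j-1}$.

By the first paragraph, $H_j\cap\Stab(y^{-1}A)$ is infinite. Write $\Stab(y^{-1}A)=gPg^{-1}$. Since we have an $H_j$-filling,
\[ y^{-1}ky\in N\cap gPg^{-1}=gN_Pg^{-1}\subseteq H_j. \]
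Replacing $h_j$ by $y^{-1}kyh_j$ keeps its image in $\bar G$ and turns $z$ into $kz$. This contradicts minimality. So $z=1$, and $(h_j)$ is a solution in $G$.
\end{proof}

\subsection*{The main construction}
\begin{proof}[Proof of Lemma~\ref{lem:lifting}]
Let $\cH$ be the set of subgroups that occur in $\cE$. Let $c(\cH)$ be the number of conjugacy classes of infinite members of $\cI(\cH)$. It is finite by Lemma~\ref{lem:intersections}. We argue by induction on $c(\cH)$, for all groups $G$ at once.

Suppose first that every $H\in\cH$ is finite or has finite index. This includes the case $c(\cH)=0$. Choose a normal subgroup $N\subseteq G_1$ of finite index that lies in all $H\in\cH$ of finite index. By residual finiteness we can also require that $N$ contains no non-trivial element of $H_1c_1\cdots H_nc_n$ for those equations whose subgroups are all finite. These equations are then lifted. For any other equation, take preimages $h_j$ of a solution, with product $z\in N$, and an index $j$ with $N\subseteq H_j$. Multiplying $h_j$ on the left by a suitable conjugate of $z^{-1}$ gives a solution in $G$ with the same image.

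Now suppose that some $H\in\cH$ is infinite and of infinite index. We proceed in four steps.

\emph{Step 1: the peripheral subgroups.} By Lemma~\ref{lem:intersections}, every infinite member of $\cI(\cH)$ contains a minimal infinite member. Choose one minimal infinite member $I$ from each conjugacy class, and let $\cP$ consist of their commensurators $P=\Comm(I)$. Write $I=I_P$. The index $[P:I_P]$ is finite, so $P$ is quasiconvex and equal to its own commensurator. By minimality,
\begin{equation}\label{eq:full}
L\in\cI(\cH)\text{ and }L\cap gPg^{-1}\text{ infinite}\quad\Longrightarrow\quad gI_Pg^{-1}\subseteq L.
\end{equation}
If $P\cap gP'g^{-1}$ is infinite, then \eqref{eq:full} and minimality give $I_P=gI_{P'}g^{-1}$. So $P=P'$ and $g\in P$. Thus $\cP$ is almost malnormal. One of its members has infinite index, so all its members are proper.

By \eqref{eq:full}, a filling with $N_P\subseteq I_P$ for all $P$ is an $L$-filling for every $L\in\cI(\cH)$. We consider only fillings with
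\[ N_P\subseteq I_P\cap\dot P\cap G_1. \]
Since $G$ is residually finite, arbitrarily long fillings of this kind exist. For sufficiently long ones, $\bar G$ is hyperbolic and virtually special, and the images of the members of $\cH$ form a set $\bar\cH$ of quasiconvex subgroups.

\emph{Step 2: bounding the conjugators.} Let $L$ be an infinite member of $\cI(\bar\cH)$, and let $z\in L$ have infinite order. As the groups $\bar P$ are finite, $z$ acts loxodromically on $\bar X$. A geodesic line joining its two fixed points contains a point $p\in\bar G$. Every coset $\bar g\bar H$ fixed by $L$ contains $\langle z\rangle\bar g$. By Theorem~\ref{thm:filling}~(i) and (ii), this coset passes within a distance of $p$ that is bounded in terms of $\delta$ and $\lambda$ alone.

Hence there is a finite ball $B\subseteq G$, independent of the filling, such that every infinite member of $\cI(\bar\cH)$ is conjugate to an intersection of subgroups $\bar g\bar H\bar g^{-1}$ with $g\in B$ and $H\in\cH$.

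\emph{Step 3: choosing the filling.} Let $\cI_B\subseteq\cI(\cH)$ be the finite set of all intersections of subgroups $gHg^{-1}$ with $g\in B$ and $H\in\cH$. By Lemma~\ref{lem:onefilling}, we can choose the filling so long that it lifts $\cE$ and also the equations
\[ x_1x_2=1,\qquad x_1\in I,\ x_2\in I',\qquad\text{for all }I,I'\in\cI_B. \]
Then the image of $I\cap I'$ is $\bar I\cap\bar I'$ for all $I,I'\in\cI_B$. With Step~2 it follows that every infinite member of $\cI(\bar\cH)$ is conjugate to the image of an infinite member of $\cI(\cH)$. The minimal infinite members of $\cI(\cH)$ have finite images. Therefore $c(\bar\cH)<c(\cH)$.

\emph{Step 4: induction.} The kernel of the filling lies in $G_1$. Apply the induction hypothesis to $\bar G$, the images of the equations in $\cE$, and $\bar G_1$. This gives a finite quotient $Q$ of $\bar G$. The kernel of $G\to Q$ lies in $G_1$, and every solution in $Q$ lifts first to $\bar G$ and then to $G$.
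\end{proof}

\end{document}
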